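\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{question}{Question}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\injdim}{injdim}
\DeclareMathOperator{\GKdim}{GKdim}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sV}{\mathsf V}
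\newcommand{\ad}{\mathrm{ad}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title[Hopf algebras of finite GK-dimension]
{Dualising complexes for noetherian Hopf algebras\\
of finite Gelfand--Kirillov dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an affine noetherian Hopf algebra of finite Gelfand--Kirillov
dimension over any field. We prove that $\injdim A\leq\GKdim A$. If the upper
limit which defines $\GKdim A$ is a limit, we prove that $A$ is
Artin--Schelter Gorenstein. For these algebras the theorems of Brown and Zhang
on rigid dualising complexes and twisted Poincar\'e duality therefore hold
without their Gorenstein hypothesis. No polynomial identity, normal element or
condition on the coradical is used.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{}
Brown and Zhang \cite{BZ} determined the rigid dualising complex of a
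noetherian Hopf algebra $A$ over a field $k$ under two hypotheses. The first is
that the antipode $S$ is bijective. The second is that $A$ is
\emph{AS-Gorenstein}: on each side, $A$ has finite injective dimension $d$, and
$\Ext^j_A(k,A)$ is one-dimensional for $j=d$ and zero otherwise. The first
hypothesis is now known to be superfluous. Whether the second always holds is
the question of Brown and Goodearl \cite{BG}, and even the finiteness of $d$
has been known only for particular classes of algebras. The aim of this paper
is to derive these homological properties from the growth of $A$.

\subsection{Injective dimension}\label{s0.2}
Our first result is proved in (\ref{s4.3}).

\begin{theorem}
Let $A$ be an affine noetherian Hopf algebra over a field, with
$\GKdim A<\infty$. Then
$$\injdim{}_AA\;=\;\injdim A_A\;\leq\;\GKdim A.$$
In particular, $A$ is a dualising complex over itself.
\end{theorem}

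\subsection{Rigid dualising complexes}\label{s0.3}
Let $C\ni1$ be a finite dimensional generating subspace of $A$. We say that $A$
has \emph{regular growth} if $\log\dim C^n/\log n$ converges to a finite limit.
This does not depend on $C$. It holds, for instance, if $\dim C^n$ lies between
two positive multiples of a power of $n$. In (\ref{s5.2}) we prove:

\begin{theorem}
Every affine noetherian Hopf algebra $A$ of regular growth is AS-Gorenstein, of
dimension $d\leq\GKdim A$. Consequently $A$ has rigid dualising complex
$${}^{\nu}A^1[d],\qquad \nu=S^2\xi,$$
where $\xi$ is the left winding automorphism given by the right module
$\Ext^d_A(k,A)$.
\end{theorem}

\subsection{Twisted Hochschild groups}\label{s0.4}
The Gorenstein hypothesis disappears in the same way from
\cite[Theorem 0.4]{BZ}.

\begin{corollary}
Let $A$ be as in Theorem \ref{s0.3}, of finite global dimension $d$. Then
$H^j(A,M)\cong H_{d-j}(A,{}^{\nu^{-1}}M)$ for all bimodules $M$ and all $j$. In
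particular $H_d(A,A^\nu)\cong Z(A)$ and $H^d(A,{}^\nu A)\cong A/[A,A]$ are
non-zero.
\end{corollary}

\subsection{Earlier work}
L\"u, Oh, Wang and Yu \cite{LOWY} showed that $S$ is bijective when $A$ is
noetherian and AS-Gorenstein, and Sciandra \cite{Sc} has shown this for all
noetherian $A$. The AS-Gorenstein property was proved for affine noetherian PI
Hopf algebras by Wu and Zhang \cite{WZ}; see \cite{HTWZ} for the removal of
``affine'' and \cite{CDX} for braided versions. Lu, Wu and Zhang \cite{LWZ}
proved it when $A$ has a connected noetherian associated graded algebra with
enough normal elements. Zhuang \cite{Zh} proved it for connected Hopf algebras
of finite GK-dimension over algebraically closed fields of characteristic zero.
Brown's report \cite{Br} lists the other known cases. These results use
structural information about $A$, and most of them also give the Auslander
condition, which we do not treat. For arbitrary noetherian Hopf algebras, Zhao
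and Zhou \cite{ZZ} recently proved GK-homogeneity by estimating the dimensions
of products with coideals; Proposition \ref{s2.1} is an estimate of the same
family.

We do not settle the Brown--Goodearl question in full. We say nothing about
non-affine algebras or infinite GK-dimension, and for irregular growth we
obtain only Theorem \ref{s0.2}.

\subsection{The method}
The elements of $A$ whose degree lies below a slowly moving threshold form a
Hopf algebra $\cA_t$ in a category of sequences of vector spaces. We prove by
counting dimensions that a suitable $\cA_t$ is AS-Gorenstein. An iteration, in
which ranks decay exponentially while degrees grow linearly, carries enough of
this back to $A$.

Several ideas are borrowed. The passage to a limit at well chosen scales
follows the treatment of Gromov's theorem by van den Dries and Wilkie
\cite{DW}. The tilings of \S2 are linear analogues of those of Ornstein and
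Weiss \cite{OW}, built on F\o lner subspaces as in Elek's work \cite{El}. We use
them as random partitions are used in the theory of asymptotic dimension.
Proposition \ref{s2.5} is modelled on Wilder's finiteness theorem for
cohomologically locally connected spaces. Weak finiteness is used in the manner
of Skryabin \cite{Sk}, and Lemma \ref{s3.4} adapts a theorem of Farrell
\cite{Fa} on groups.

\subsection{}
The tools are assembled in \S\S1 and 2. The algebras $\cA_t$ are studied in
\S3. Theorem \ref{s0.2} is proved in \S4, and Theorem \ref{s0.3} and its
corollary in \S5. Examples are in \S6.

\section{General preparations}

\subsection{Standard notation}\label{s1.1}
Until \S6, $A$ is an affine Hopf algebra over an arbitrary field $k$,
noetherian on both sides, with $D=\GKdim A<\infty$. Modules are left modules
unless we say otherwise. We write $\Delta(a)=a_1\otimes a_2$ and
$J=\ker\epsilon$.

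The antipode of a noetherian Hopf algebra is bijective
\cite[Theorem 6.1]{Sc}. We use $S$ to pass between left and right modules. For
a module $X$, the maps
\begin{equation}\label{untwist}
a\otimes x\mapsto a_1\otimes a_2x,\qquad a\otimes x\mapsto a_1x\otimes a_2
\end{equation}
are isomorphisms from the free module on the vector space $X$ to the tensor
product modules $A\otimes X$ and $X\otimes A$. Being noetherian, $A$ is weakly
finite: a split injection between free modules of the same finite rank is
bijective.

Fix a finite dimensional generating subcoalgebra $C\ni1$. Put $A_n=C^n$,
$J_n=J\cap A_n$ and $h(n)=\dim A_n$, and fix an integer $\kappa\geq1$ with
$S^{\pm1}(A_1)\subseteq A_\kappa$. Each $A_n$ is a subcoalgebra,
$S^{\pm1}(A_n)\subseteq A_{\kappa n}$, and $J_n\subseteq A_nJ_1$. Since $h$ is
polynomially bounded,
\begin{equation}\label{folner}
\liminf_{L\to\infty}\;h(L+l)/h(L-l)=1\qquad\text{for every }l.
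\end{equation}
Let $K^r$ be the subcomplex of the bar resolution of $k$ given by
$$K^r_j=A\otimes\bar K^r_j,\qquad
\bar K^r_j=\sum_{n_1+\dots+n_j\leq r}A_{n_1}\otimes\dots\otimes A_{n_j}.$$

\subsection{Non-commutative rank}\label{s1.2}
We need the following known theorem of linear algebra; see \cite{IQS}.

\begin{theorem}
Let $E,F$ be finite dimensional vector spaces, let $\cB\subseteq\Hom_k(E,F)$ be
a subspace, and let $c$ be the maximum of $\dim E'-\dim\cB E'$ over the
subspaces $E'\subseteq E$. For some $e\geq1$ there is an element of
$\cB\otimes M_e(k)$ whose kernel has dimension $ec$.
\end{theorem}

It is usually stated for square matrices over a large field. Padding with zeros
gives the rectangular case. If $k$ is finite, pass to a finite extension $k'$
and embed $k'$ in a matrix algebra over $k$. The number $c$ is unchanged,
because the largest maximising subspace is Galois stable.

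\subsection{Windows}\label{s1.3}
By Hilbert's basis theorem there is a non-decreasing function $g\geq1$ with the
following property. If $\dim T\leq\mu$, and a right action of the generating
space $A_1$ on $T$ satisfies all relations of $A$ of degree at most $g(\mu)$,
then it makes $T$ an $A$-module.

\begin{definition}
A \emph{window of exponent} $\gamma$ is a pair of real sequences $R_i\geq1$ and
$\lambda_i\to\infty$ such that, with $r_t=\lfloor R_i\lambda_i^t\rfloor$,
$$h(r_t)=\lambda_i^{\gamma t+o(1)}h(r_0)\qquad(i\to\infty)$$
for each $t\in[0,1]$. It is \emph{remote} if $R_i\geq(\mu_i+1)g(\mu_i)$, where
$\mu_i=\lceil\lambda_i^{\gamma+1}\rceil$.
\end{definition}

We usually suppress $i$. For $s<t$ the \emph{subwindow}
$(R\lambda^s,\lambda^{t-s})$ has the same exponent, and is remote if the
original window is.

\begin{lemma}
There is a remote window of exponent $\gamma\leq D$.
\end{lemma}

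\begin{proof}
Put $a_j=\log_2h(2^j)$ and $u(i)=\liminf_j(a_{j+i}-a_j)$. Then $u$ is
superadditive and $0\leq u(i)\leq Di$, so $u(i)/i$ converges to some
$\gamma\leq D$. For each $i$ there are arbitrarily large $j_i$ such that
$a_{j_i+i}-a_{j_i}\leq u(i)+1$, and $a_{j+l}-a_j\geq u(l)-1$ for all
$j\geq j_i$ and $l\leq i$. For $0\leq l\leq i$ we get
$$u(l)-1\;\leq\; a_{j_i+l}-a_{j_i}\;\leq\; u(i)-u(i-l)+2,$$
and both bounds are $\gamma l+o(i)$. Take $\lambda_i=2^i$ and $R_i=2^{j_i}$,
with $j_i$ large enough for remoteness.
\end{proof}

\subsection{The algebras $\cA_t$}\label{s1.4}
Fix a window and a non-principal ultrafilter on the indices $i$, to which
``almost all'' refers. Sequences of finite dimensional vector spaces, with
sequences of linear maps identified when they agree for almost all $i$, form a
rigid symmetric monoidal abelian category in which short exact sequences split.
Let $\sV$ be its category of ind-objects, and call the original objects
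\emph{compact}.

Then $\sV$ is a Grothendieck category with an exact tensor product. Compact
objects are finitely presented and projective, and the unit object $k$ is
simple. Call an object \emph{split} if it is a countable union of compact
subobjects. Split objects are direct sums of compact ones, so they are
projective, and they are closed under tensor products. A sequence of arbitrary
vector spaces is regarded as an object of $\sV$, namely the union of its
sequences of finite dimensional subspaces.

For $0<t<1$ put
$$\cA_t=\bigcup_{s<t}A_{r_s},\qquad \cJ_t=\bigcup_{s<t}J_{r_s}.$$
Since $r_{s'}/r_s\to\infty$ for $s<s'$, the split object $\cA_t$ is a Hopf
algebra in $\sV$ with bijective antipode. Formulae in Sweedler notation, such
as (\ref{untwist}), remain valid for its modules. All such parameters
$s,t,u,\dots$ will lie in $(0,1)$.

A module $\cA_t\otimes X$ with $X\in\sV$ is called \emph{induced}. Induced
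modules are flat, so they can be used to compute $\Tor^{\cA_t}$, which takes
values in $\sV$. An induced module is projective if $X$ is split, and we call it
\emph{finite free} if $X$ is compact. A finite free module $F$ has a dual
$F^\vee=X^*\otimes\cA_t$, a right module. If $M$ has a resolution $F$ by finite
free modules, possibly of infinite length, $\Ext^j(M,\cA_t)$ denotes the module
$H^j(F^\vee)$.

By compactness, a finite diagram of finite free $\cA_t$-modules is induced from
$\cA_s$ for some $s<t$. It also determines, for almost all $i$, a diagram of
free $A$-modules $F^{(i)}=A\otimes X_i$, in which any given finite set of
identities still holds. Exactness need not be preserved; this is the subject of
\S4.

\subsection{Size}\label{s1.5}
Let $x=(x_i)$ be a sequence of positive reals and $X\in\sV$. We write
$X\preceq x$ if, for every $\eta>0$, every morphism from a compact object $U$
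to $X$ kills a compact subobject of $U$ whose codimension is at most
$\lambda^\eta x$ for almost all $i$. For example $\cA_t\preceq h(r_t)$.

\begin{lemma}
\begin{enumerate}
\item The condition $X\preceq x$ passes to subobjects, quotients and
extensions.
\item If $X\preceq x$ and $X'\preceq x'$, then $X\otimes X'\preceq xx'$.
\item If $V$ has a compact subobject of dimension $v>0$ and
$V\otimes X\preceq vx$, then $X\preceq x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate, using the projectivity of compact objects for quotients.
For (b), a morphism from a compact object to $X\otimes X'$ factors through the
tensor product of two such morphisms. In (c) we may take $V$ compact of
dimension $v$. Write $X=\varinjlim X_\alpha$ with $X_\alpha$ compact, and use
that the kernel of $V\otimes U\to V\otimes X_\alpha$ is
$V\otimes\ker(U\to X_\alpha)$.
\end{proof}

\section{Hopf algebra preparations}

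\subsection{Matrices of maximal rank}\label{s2.1}
Here $X^p$ denotes the rows of length $p$ with entries in $X$.

\begin{proposition}
Let $L\geq\kappa r$ and let $\alpha>0$ be rational. There is a $p\times q$
matrix $b$ with entries in $A_L$, where $p/q=\alpha$, such that the map
$$A_r^p\to A_{L+r}^q,\qquad x\mapsto xb,$$
either is injective or has image containing $A_{L-\kappa r}^q$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{s1.2} to the space of all such matrices of some size with
ratio $\alpha$. If the entries of a subspace $E'\subseteq A_r^p$ span $X$, then
$\cB E'=(XA_L)^q$. So, after multiplying $p$ and $q$ by $e$, we obtain $b$ and
$X\subseteq A_r$ such that $U=\ker b$ has dimension $p\dim X-q\dim X'$, where
$X'=XA_L$. Counting dimensions gives $X^pb=(X')^q$.

For a subspace $W\subseteq A$, let $W^\sharp$ be the image of $W\otimes A$
under the automorphism $x\otimes a\mapsto x_1\otimes x_2a$ of the free right
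module $A\otimes A$. It is a free direct summand of rank $\dim W$. The identity
$$x_1y\otimes x_2=\Delta(xy_1)\,(1\otimes S(y_2))\qquad(x\in X,\ y\in A_L)$$
shows that $b\otimes1$ maps $(X^\sharp)^p$ into $(X'^\sharp)^q$.

Choose a linear projection $\pi:A_r^p\to U$. Then
$(b,\pi):A_r^p\to A^q\oplus U$ is injective, so $(b,\pi)\otimes1$ is a split
injection of right modules. It restricts to a split injection
$$(X^\sharp)^p\longrightarrow(X'^\sharp)^q\oplus(U\otimes A)$$
between free modules of equal rank, which is therefore bijective. For $u\in U$
the only preimage of $(0,u\otimes1)$ is $u\otimes1$, so
$u\otimes1\in(X^\sharp)^p$. Thus each entry $x$ of $u$ satisfies
$x_1\otimes S(x_2)\in X\otimes A$, and the right coideal generated by $x$ lies
in $X$.

If $U\neq0$, it follows that $X$ contains a non-zero right coideal. Take $x$ in
this coideal with $\epsilon(x)=1$. Then $1=x_1S(x_2)\in XA_{\kappa r}$, whence
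$A_{L-\kappa r}\subseteq X'$.
\end{proof}

\subsection{Ranks of subspaces}\label{s2.2}
An \emph{$A$-algebra} is an algebra $Y$ with an algebra map $A\to Y$, which we
omit from the notation. Tensor products of $A$-algebras are $A$-algebras
through $\Delta$. Call $Y$ \emph{admissible} if no tensor power $Z$ of $Y$ has
a surjection of modules $Z^p\to Z^q$ with $p<q$. For a subspace
$\Sigma\subseteq Y$ put
$$\rk\Sigma=\inf\{p/q:\ \Sigma^q\text{ lies in a $p$-generator left submodule
of }Y^q\}.$$

\begin{lemma}
\begin{enumerate}
\item $\rk Y\Sigma=\rk\Sigma$ and
$\rk(\Sigma\otimes\Sigma')\leq\rk\Sigma\cdot\rk\Sigma'$.
\item If $Y$ is admissible and $\rk\Sigma<1$, then $1\notin\Sigma$.
\item $\rk(\Sigma A_l)\leq\rk(\Sigma A_r)\,h(l+(\kappa+1)r)/h(r)$ for all
$l,r\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from the definitions. For (c), which is an analogue of
Ruzsa's triangle inequality, use Proposition \ref{s2.1} with $L=l+\kappa r$ and
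any $\alpha>h(L+r)/h(r)$. Injectivity is impossible, so
$(\Sigma A_l)^q\subseteq(\Sigma A_r)^pb$. Hence
$\rk(\Sigma A_l)\leq\alpha\rk(\Sigma A_r)$.
\end{proof}

For an $A$-module $N$, regard $Y\otimes N$ as an $A$-$Y$-bimodule with diagonal
left action. A \emph{$Y$-map} from $N$ to $N'$ is a bimodule homomorphism
$f:Y\otimes N\to Y\otimes N'$. It satisfies
\begin{equation}\label{ymap}
f(y\otimes ax)=a_2\,f(1\otimes x)\,S^{-1}(a_1)y.
\end{equation}
Let $Y_\ad$ be $Y$ with the action $a\triangleright y=a_2yS^{-1}(a_1)$, for
which $1$ is invariant. Restriction to $1\otimes N$ identifies $Y$-maps with
$A$-linear maps $N\to Y_\ad\otimes N'$. Note that
$A_l\triangleright\Sigma\subseteq Y\Sigma A_{\kappa l}$.

\subsection{Tilings}\label{s2.3}

\begin{lemma}
For each $n$ there are an admissible $A$-algebra $Y$, left ideals $\Sigma_l$ of
$Y$ for $0\leq l\leq n$, and a $Y$-map $\pi$ from $A$ to $A$ such that,
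whenever the terms are defined:
\begin{enumerate}
\item $\rk\Sigma_l\leq1-h(n-l)/h(n)$ and
$\Sigma_lA_{l'}\subseteq\Sigma_{l+l'}$;
\item $(1\otimes\epsilon)\pi=1\otimes\epsilon$ and
$\pi(Y\otimes A_l)\subseteq Y\otimes A_{l+n}$;
\item $\pi(1\otimes J_l)\subseteq\Sigma_{\kappa l}\otimes J$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{folner}), choose $L_j$ with $h(L_j+j)/h(L_j-j)\to1$. Apply Proposition
\ref{s2.1} with $r=n$ and with $\alpha_j$ less than, but asymptotic to,
$h(L_j-\kappa n)/h(n)$. The resulting maps $b_j$ must be injective. Their
images $V_j\subseteq A_{L_j+n}^{q_j}$ satisfy $\dim A_lV_j/\dim V_j\to1$ for
each $l$.

Let $Y$ be $\prod_j\End_k(V_j)$ modulo the ideal of sequences of rank
$o(\dim V_j)$. Left multiplication followed by a fixed projection onto $V_j$
defines an algebra map $A\to Y$. Each $Y^{\otimes e}$ maps to the algebra built
in the same way from the spaces $V_j^{\otimes e}$, so a comparison of ranks
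shows that $Y$ is admissible.

Identify $V_j$ with $A_n^{p_j}$ through $b_j$. This embeds $\End_k(A_n)$
diagonally in $Y$, and $a\in A_l$ acts on $A_{n-l}^{p_j}$ by multiplication. Let
$E_l\in\End_k(A_n)$ be a projection onto $A_{n-l}$, and put
$\Sigma_l=Y(1-E_l)$. The bound on $\rk\Sigma_l$ holds already in the matrix
algebra $\End_k(A_n)$. Also $aE_{l+l'}=E_laE_{l+l'}$ for $a\in A_{l'}$. This
proves (a).

Let $w$ run through a basis of $A_n$. Define $e_w\in\End_k(A_n)$ by
$e_w(w')=\delta_{ww'}1$, and put $\sigma=\sum w\otimes e_w\in A\otimes Y$. Then
$\sum we_w=1$ in $Y$. For $a\in A_l$, both $a\sigma E_l$ and $\sigma aE_l$ lie
in $A\otimes\End_k(A_n)$ and send $x$ to $aE_l(x)\otimes1$. Therefore
$$a\sigma\equiv\sigma a\pmod{A\otimes\Sigma_l}.$$
Identify the free bimodule $A\otimes Y$ with $Y\otimes A$ by (\ref{untwist}).
Multiplication corresponds to $1\otimes\epsilon$, while $A_l\otimes Y$ and
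$A\otimes\Sigma_l$ correspond to $Y\otimes A_l$ and $\Sigma_l\otimes A$. Let
$\pi$ send the generator to $\sigma$. Then (b) is clear. For $a\in J_l$, the
element $\pi(1\otimes a)=a_2\sigma S^{-1}(a_1)$ is congruent to
$a_2S^{-1}(a_1)\sigma=0$ modulo $A\otimes\Sigma_{\kappa l}$. With (b), this
gives (c).
\end{proof}

\subsection{A chain map of small rank}\label{s2.4}
Fix a window of exponent $\gamma$, and put $m=\lfloor\gamma\rfloor+1$. The
complex
$$\cL_t=(\cJ_t\to\cA_t)^{\otimes m}$$
is a resolution of $k$, with term $\cJ_t^{\otimes m}$ in degree $m$. By
(\ref{untwist}), its terms in lower degrees are induced, and remain so when
tensored on either side with any module.

\begin{proposition}
Let $s<t$. There is a sequence of admissible $A$-algebras $Y$, with subspaces
$\Sigma$, such that
\begin{equation}\label{thin}
\rk(\Sigma A_{r_s})\,h(cr_t)/h(r_s)\longrightarrow0
\qquad\text{for every integer }c\geq1,
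\end{equation}
and with the following property. Put $\cY=(Y\otimes\cA_t)_\ad$. There is an
$\cA_t$-linear chain map $\tau:\cL_t\to\cY\otimes\cL_t$ which lifts the unit
$k\to\cY$ and satisfies
$$\tau(J_{r_s}^{\otimes m})\subseteq
\Sigma\otimes\cA_t\otimes\cJ_t^{\otimes m}.$$
\end{proposition}

\begin{proof}
Put $c_1=m(\kappa+1)$ and $c_0=c_1+\kappa+1$. Choose $t'\in(s,t)$ with
$m(t'-s)>\gamma(t-s)$. Cut $[r_{t'},2r_{t'}]$ into steps of length $c_0r_s$.
Since $h(2r_{t'})/h(r_{t'})=\lambda^{o(1)}$, some $n$ in this interval
satisfies
$$1-\frac{h(n-c_0r_s)}{h(n)}\;\leq\;\log\frac{h(n)}{h(n-c_0r_s)}
\;\leq\;\lambda^{s-t'+o(1)}.$$
Let $Y_0,\Sigma_l,\pi$ be given by Lemma \ref{s2.3} for this $n$. Put
$Y=Y_0^{\otimes m}$ and $\Sigma=\Sigma_{(c_0-1)r_s}^{\otimes m}$. Then
$\Sigma A_{r_s}\subseteq\Sigma_{c_0r_s}^{\otimes m}$, so the quantity in
(\ref{thin}) is at most $\lambda^{m(s-t')+\gamma(t-s)+o(1)}$, which tends to
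zero.

Write $\Lambda=(J\to A)$ and $\Lambda(l)=(J_l\to A_l)$. For a module $X$,
(\ref{untwist}) gives mutually inverse module maps between $X\otimes A$ and
$A\otimes X$,
$$x\otimes a\mapsto a_2\otimes a_3S^{-1}(a_1)x,\qquad
a\otimes x\mapsto a_1S(a_3)x\otimes a_2.$$
They are natural in $X$ and commute with the counit. So they identify the
resolutions $X\otimes\Lambda$ and $\Lambda\otimes X$ of $X$. They keep a factor
from $\Lambda(l)$ inside $\Lambda(l)$, while multiplying $x$ on the left by
elements of $A_{(\kappa+1)l}$. Composing such maps gives an isomorphism of
complexes of $A$-$(Y\otimes A)$-bimodules
$$\Theta:\;Y\otimes A\otimes\Lambda^{\otimes m}\longrightarrow
(Y_0\otimes\Lambda)^{\otimes m}\otimes A,$$
which sends $1\otimes\Lambda(l)^{\otimes m}$ into
$(A_{c_1l}\otimes\Lambda(l))^{\otimes m}\otimes A_{c_1l}$.

By Lemma \ref{s2.3}(b), $\tau=\Theta^{-1}(\pi^{\otimes m}\otimes1)\Theta$ is a
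chain map lifting the identity of $Y\otimes A$, and
$$\tau(1\otimes\Lambda(l)^{\otimes m})\subseteq
Y\otimes A_{c_1(2l+n)}\otimes\Lambda(l+n)^{\otimes m}.$$
Hence it defines a map $\cL_t\to\cY\otimes\cL_t$. Finally
$\pi(A_{c_1r_s}\otimes J_{r_s})\subseteq\Sigma_{(c_0-1)r_s}\otimes J$ by Lemma
\ref{s2.3}(a,c), and $\Theta^{-1}$ respects left ideals in the factors $Y_0$.
This gives the last assertion.
\end{proof}

\subsection{An estimate for Tor}\label{s2.5}
Let $s<t$. By a \emph{Hopf module} we mean a right $\cA_s$-module $M$ with a
left $\cA_t$-coaction $x\mapsto x_{-1}\otimes x_0$ which sends $xa$ to
$x_{-1}a_1\otimes x_0a_2$. One example is $\cA_t$. For a second, let $l$ be a
sequence of integers with $r_s\leq l\leq r_{t'}$ for some $t'<t$, and put
\begin{equation}\label{dualball}
M_l=\varinjlim_{u\uparrow s}\;(A_{l-r_u})^*,
\end{equation}
the maps being restrictions. The action is $(fa)(y)=f(ay)$, and the coaction is
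defined by $f_{-1}f_0(y)=S^{-1}(y_1)f(y_2)$. Clearly $M_l\preceq h(l)$.

For a Hopf module $M$, an $\cA_t$-module $V$ and an $\cA_s$-module $N$, there
is a natural isomorphism
\begin{equation}\label{absorb}
\Tor^{\cA_s}_j(M,V\otimes N)\;\cong\;V\otimes\Tor_j^{\cA_s}(M,N).
\end{equation}
It is induced by the isomorphism of bar complexes
$$x[a^1|\dots|a^j](v\otimes y)\;\mapsto\;
x_{-1}a^1_1\cdots a^j_1v\otimes x_0[a^1_2|\dots|a^j_2]y.$$

\begin{proposition}
Let $M\preceq x$ be a Hopf module and $N\preceq y$ an $\cA_s$-module. Then
$\Tor_j^{\cA_s}(M,N)\preceq xy/h(r_s)$ for all $j$.
\end{proposition}

\begin{proof}
Let $u<s$ and $r=r_u$. By (\ref{folner}), choose a sequence $L$ with
$h(L+r_t)-h(L-\kappa r)\leq h(L)/h(r)$. Proposition \ref{s2.1} gives matrices
$b$ over $A_L$ with $p/q\leq3h(L)/h(r)$ and
$A_{L-\kappa r}^q\subseteq A_r^pb$. Consider the $\cA_t$-module
$$V=\bigcup_{t'<t}A_{L+r_{t'}}^q.$$
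It has a compact subobject of dimension $v=qh(L)$. Let $V_0$ be the sum of the
span of the rows of $b$ and a complement of $A_{L-\kappa r}^q$ in $V$. Then
$V_0\preceq v/h(r)$ and $V=\cA_sV_0$. By (\ref{untwist}) there is an exact
sequence
$$0\to N'\to\cA_s\otimes(V_0\otimes N)\to V\otimes N\to0$$
with induced middle term, and $N'\preceq h(r_s)vy/h(r)$.

By (\ref{absorb}), $V\otimes\Tor_j(M,N)$ is a quotient of
$M\otimes V_0\otimes N$ if $j=0$, and embeds in $\Tor_{j-1}(M,N')$ if $j>0$. By
induction on $j$, it is $\preceq xvy/h(r)$ in either case. Lemma \ref{s1.5}(c)
gives $\Tor_j(M,N)\preceq xy/h(r_u)$. Now let $u$ tend to $s$.
\end{proof}

\section{Homological integrals in a window}

\subsection{Non-vanishing}\label{s3.1}
For an $\cA_t$-module $N$, form the complex of bar cochains
$$C(N)=\varinjlim_{u\downarrow0}\;(\bar K^{r_u})^*\otimes N,$$
the maps being restrictions. The functor $C$ is exact. Put $\cQ_t=C(\cA_t)$.
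This is a complex of induced right modules, and
$\cQ_t=\cQ_s\otimes_{\cA_s}\cA_t$ for $s<t$.

\begin{lemma}
For each $t$ there is $j\leq\gamma$ with $H^j(\cQ_t)\neq0$.
\end{lemma}

\begin{proof}
Suppose not. Then $H^jC$ vanishes on induced modules for $j<m$. So for every
$N$ the resolution $N\otimes\cL_t$ gives a monic iterated connecting map
$$H^0C(N)\longrightarrow H^mC(N\otimes\cJ_t^{\otimes m}).$$
Choose $u<s<t$, take $Y,\Sigma,\tau$ from Proposition \ref{s2.4}, and put
$N=Y_\ad/(\cA_t\triangleright\Sigma)$. By (\ref{thin}) and Lemma \ref{s2.2},
$1\notin Y\Sigma A_{\kappa r_t}$ for almost all $i$. Thus $1$ gives a non-zero
morphism $k\to H^0C(N)$.

The comparison theorem gives a chain map
$\cA_s\otimes\bar K^{r_u}\to\cL_s$ over $k$. Compose it with $\tau$ and with the
map $\cY\to N$ induced by $1\otimes\epsilon$. The result is a chain map to
$N\otimes\cL_t$ which lifts $1$, so its component in degree $m$ represents, up
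to sign, the connecting image of $1$. That component is zero, since $\Sigma$
maps to zero in $N$. This is a contradiction.
\end{proof}

\subsection{Finite dimensional modules}\label{s3.2}

\begin{lemma}
Suppose that the window is remote and $H^j(\cQ_t)\neq0$. There are $s<t$, a
sequence $T$ of right $A$-modules of dimension at most $\mu$, and a morphism
$T\to H^j(\cQ_s)$ such that the composite $T\to H^j(\cQ_x)$ is non-zero and
$\cA_x$-linear for all $x\in[s,t]$.
\end{lemma}

\begin{proof}
Given $u$, let $Z(n)$ be the space of cocycles $K^{r_u}_j\to A$ which send
$\bar K_j^{r_u}$ into $A_n$. Choose $u<v<s<t$ so that $Z(r_v)\to H^j(\cQ_t)$ is
non-zero. Put $Z=Z(2r_v)$ and $l=4r_v$, take $u'<u$, and let $W$ be the kernel
of the bar differential
$$(A_l)^*\otimes\bar K_j^{r_{u'}}\longrightarrow
(A_{l-r_{u'}})^*\otimes\bar K_{j-1}^{r_{u'}}.$$
Let $U\subseteq Z$ be the annihilator of $W$ under evaluation. By linear
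duality, each element of $U$ restricts on $K^{r_{u'}}$ to the coboundary of a
cochain with values in $A_l$. So $U$ maps to zero in $H^j(\cQ_s)$.

Form the module $M_l$ of (\ref{dualball}) over $\cA_u$. Then $W$ maps to the
cycles of its bar complex, and evaluation on $Z$ kills the boundaries. Hence
$W\to Z^*$ factors through $\Tor_j^{\cA_u}(M_l,k)$, which is
$\preceq\lambda^\gamma$ by Proposition \ref{s2.5}. Therefore $\dim Z/U\leq\mu$.

As $r_v>\mu$, there is $a\in[r_v,2r_v)$ with $Z(a+1)\subseteq Z(a)+U$. Choose a
linear map $Z(a)\otimes A_1\to Z(a)$, written $z*y$, such that $zy-z*y\in U$.
By induction,
\begin{equation}\label{star}
zy^1\cdots y^n-z*y^1*\dots*y^n\in UA_n\qquad(y^1,\dots,y^n\in A_1).
\end{equation}
The subspaces $U_n=Z(a)\cap UA_n$ increase with $n$, and have codimension at
most $\mu$ in $Z(a)$. So $U_n=U_{n+g(\mu)}$ for some
$n\leq\mu g(\mu)\leq R$. By (\ref{star}), the operation $*$ descends to
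$T=Z(a)/U_n$ and satisfies the relations of degree at most $g(\mu)$. Thus $T$
is a sequence of $A$-modules.

Since $U\cA_x$ maps to zero in $H^j(\cQ_x)$ for $x\geq s$, the morphism
$Z(a)\to H^j(\cQ_x)$ factors through $T$, and by (\ref{star}) the resulting
morphism is $\cA_x$-linear. It is non-zero for $x\leq t$, because
$Z(r_v)\subseteq Z(a)$.
\end{proof}

\subsection{Change of scale}\label{s3.3}

\begin{lemma}
There is a remote window of exponent $\gamma\leq D$ in which
$\cA_t\otimes^{\mathbf L}_{\cA_s}k\cong k$ for all $s<t$.
\end{lemma}

\begin{proof}
Start with the window of Lemma \ref{s1.3}. By Lemma \ref{s3.1} there is a least
$d$ such that $H^d(\cQ_t)\neq0$ for some $t$. Fix such a $t$, take $s$ and $T$
from Lemma \ref{s3.2}, and turn right modules into left modules by $S$. For
$x\in[s,t]$ put
$$\cG_x=(\cQ_x^0\to\dots\to\cQ_x^d)\otimes T^*,$$
with the last term in homological degree zero. By the minimality of $d$, this
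is a resolution of $N_x=H_0(\cG_x)$. Since $T^*$ is a sequence of $A$-modules,
(\ref{untwist}) shows that its terms are induced, and that
$\cG_y=\cA_y\otimes_{\cA_x}\cG_x$ for $s\leq x<y\leq t$.

The coevaluation $k\to T\otimes T^*$ gives compatible $\cA_x$-linear maps
$k\to N_x$. They are non-zero, and hence monic. By (\ref{absorb}) the composite
$$\Tor^{\cA_x}_j(\cA_y,k)\to\Tor^{\cA_x}_j(\cA_y,N_x)\to
\Tor^{\cA_x}_j(\cA_y,N_y)\cong N_y\otimes\Tor^{\cA_x}_j(\cA_y,k)$$
is monic. Its middle term is $H_j(\cG_y)$, which vanishes for $j>0$. Also
$\cA_y\otimes_{\cA_x}k=k$, because $\cJ_y=\cA_yJ_1$. So the subwindow from $s$
to $t$ has the required property.
\end{proof}

\subsection{A criterion of Farrell type}\label{s3.4}
The next lemma is needed both for $H=\cA_t$ in $\sV$ and for $H=A$ in vector
spaces. In the second case ``compact'' means finite dimensional.

\begin{lemma}
Suppose that the $H$-module $k$ has a resolution $P$ by finite free modules,
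and put $E^j=H^j(P^\vee)$. Suppose that $E^j=0$ for $j<d$, and that there is a
non-zero map $T\to E^d$ from a compact right module, whose kernel is a directed
union of compact submodules. Then injective modules have flat dimension at most
$d$, $E^j=0$ for $j\neq d$, and the object underlying $E^d$ is isomorphic to
$k$.
\end{lemma}

\begin{proof}
The module $X=\coker(P_{d-1}^\vee\to P_d^\vee)$ contains $E^d$ and is resolved
by $P_0^\vee\to\dots\to P_d^\vee$. As in (\ref{s3.3}), after changing sides $k$
embeds in $X\otimes T^*$. So an injective module $I$ is a direct summand of
$X\otimes T^*\otimes I$, which has a resolution of length $d$ by induced
modules. This proves the first assertion.

Let $\Gamma=\Hom(k,-)$ on underlying objects; this functor is exact and
preserves filtered colimits. If a right module $M$ has a resolution by finite
free modules, and $I$ is injective, then
\begin{equation}\label{torext}
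\Gamma\Tor_j^H(M,I)\cong\Hom_H(\Ext^j(M,H),I).
\end{equation}
A compact module $M$ has such a resolution, obtained by tensoring with $P$, and
(\ref{untwist}) gives $\Ext^j(M,H)\cong E^j\otimes M^*$ as objects. Taking
$M=k$ in (\ref{torext}), we find that $E^j=0$ for $j>d$.

Let $U$ be the image of $\Ext^d(X,H)\to\Ext^d(T,H)$. It is a quotient of
$\coker(P_1\to P_0)=k$. Indeed this cokernel is $\Ext^d(X,H)$ if $d>0$, while
for $d=0$ we use that $T$ maps into $E^0$. Embed $\Ext^d(T,H)/U$ in an injective
module $I$. By (\ref{torext}) this gives an element of $\Gamma\Tor_d(T,I)$
which vanishes in $\Gamma\Tor_d(X,I)$.

The functor $\Tor_d(-,I)$ preserves monomorphisms and filtered colimits. So the
element already vanishes in $\Gamma\Tor_d(T/T',I)$, for some compact submodule
$T'$ of the kernel of $T\to X$. In other words $\Ext^d(T/T',H)$ maps into $U$.
This map is monic, as $\Ext^{d-1}(T',H)=0$. Hence $E^d\otimes(T/T')^*$ is a
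subquotient of the simple object $k$. Both factors are non-zero, and the second
contains a copy of $k$, so $E^d\cong k$.
\end{proof}

\subsection{The AS-Gorenstein condition for $\cA_t$}\label{s3.5}

\begin{proposition}
In the window of Lemma \ref{s3.3}, the $\cA_t$-module $k$ has a resolution
$\cP$ by finite free modules. The cohomology of $\cP^\vee$ is concentrated in
one degree $d\leq\gamma$, where it is one-dimensional.
\end{proposition}

\begin{proof}
For $u\leq t$ let $\cB^u$ be the complex of $\cA_t$-modules induced from the bar
resolution of $k$ over $\cA_u$. By Lemma \ref{s3.3} it is a projective
resolution of $k$. For $u<t$ put $\cK^u=\cA_t\otimes\bar K^{r_u}$, a complex of
finite free modules. Then
$$\cK^{u'}\subseteq\cB^u\subseteq\cK^u\subseteq\cB^t\qquad(u'<u<t).$$
The inclusion $\cB^u\subseteq\cB^t$ is a homotopy equivalence. So each
$\Ext^j_{\cA_t}(k,-)$ is a retract of $H^j\Hom_{\cA_t}(\cK^u,-)$, and preserves
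filtered colimits. A module with this property is a quotient of a finite free
module, and the kernel inherits the property. This constructs $\cP$. (The
argument is K.~S.~Brown's \cite{Bn}; compare \cite[Lemma 5.2]{BZ}.)

An equivalence $\cB^t\to\cP$ restricts to compatible maps
$\phi_u:\cK^u\to\cP$. Equivalences $\cP\to\cB^u$ give maps
$\psi_u:\cP\to\cK^u$. By the comparison theorem, $\phi_u\psi_u$ is homotopic to
the identity and $\psi_u\phi_{u'}$ to the inclusion. Dualising and passing to
the colimit gives $H^j(\cP^\vee)\cong H^j(\cQ_t)$.

By Lemma \ref{s3.1} the lowest non-zero cohomology lies in a degree
$d\leq\gamma$. Lemma \ref{s3.2} gives a non-zero map to it from a sequence $T$
of $A$-modules of dimension at most $\mu$. A compact subobject $U$ of the
kernel generates the compact submodule $UA_\mu$, which lies in the kernel
because $\mu\leq R$. Now apply Lemma \ref{s3.4}.
\end{proof}

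\section{Finite injective dimension}

\subsection{An iteration}\label{s4.1}
This paragraph concerns ordinary $A$-modules.

\begin{lemma}
Let $F_{m+1}\to F_m\to F_{m-1}$ be a complex of finitely generated free
$A$-modules, with differential $\partial$ and $F_m=A\otimes\bar F$. Let $Y$ be
an admissible $A$-algebra, $\Sigma\subseteq Y$ a subspace, and $r\leq l$.
Suppose that there are $(Y\otimes A)$-maps $\chi,\chi'$ such that
$\beta=1+\partial\chi+\chi'\partial$ satisfies
$$\beta(1\otimes\bar F)\subseteq\Sigma\otimes A_l\otimes A_l\bar F,
\qquad\text{and that}\qquad
\theta:=\rk(\Sigma A_r)\frac{h((2\kappa+3)l)}{h(r)}<1.$$
Then $\Hom_A(F,A)$ is exact in degree $m$.
\end{lemma}

\begin{proof}
Let $\varphi:F_m\to A$ be a cocycle, with $\varphi(\bar F)\subseteq A_{l_0}$.
Put $Z_n=Y^{\otimes n}$ and $l_n=l_0+nl$. Extension of scalars along
$Y\otimes A\to Y\otimes Z_n$ turns $\beta$ into a $Z_{n+1}$-map $\beta_n$.
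Define $Z_n$-maps $\varphi_n$ from $F_m$ to $A$ by
$$\varphi_0=\varphi,\qquad\varphi_{n+1}=(1_Y\otimes\varphi_n)\beta_n.$$
By induction, $\varphi_n=1\otimes\varphi+\zeta_n\partial$ for some $Z_n$-map
$\zeta_n$. By (\ref{ymap}),
$\varphi_n(1\otimes\bar F)\subseteq W_n\otimes A_{l_n}$, where
$$W_0=k,\qquad W_{n+1}=\Sigma\otimes Z_nW_nA_{(\kappa+1)l}.$$
Lemma \ref{s2.2} gives
$$\rk(W_{n+1}A_r)\leq\rk(\Sigma A_r)\,\rk(W_nA_{(\kappa+1)l+r})
\leq\theta\,\rk(W_nA_r).$$
So $\rk W_n\leq\theta^n$. By Lemma \ref{s2.2}(c) with $r=0$, the subspace
$A_{\kappa l_n}\triangleright W_n$ has rank at most $h(\kappa^2l_n)\theta^n$.
This is less than $1$ for large $n$, since $h$ is polynomially bounded.

For such an $n$, choose a linear form $f$ on $Z_n$ which vanishes on this
subspace and has $f(1)=1$. The map
$$(Z_n)_\ad\otimes A\to A,\qquad
z\otimes a\mapsto f(S^{-1}(a_1)\triangleright z)\,a_2,$$
is $A$-linear. Composition with it sends $1\otimes\varphi$ to $\varphi$, and
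$\varphi_n$ to zero. Hence $\varphi$ is a coboundary.
\end{proof}

\subsection{From $\cA_t$ to $A$}\label{s4.2}

\begin{proposition}
Let $F$ be an exact complex of finite free $\cA_t$-modules, and fix $j$. For
almost all $i$, the $A$-dual of $F^{(i)}_{j+1}\to F^{(i)}_j\to F^{(i)}_{j-1}$ is
exact.
\end{proposition}

\begin{proof}
Renumber so that $j=m$, and write $F_m=\cA_t\otimes\bar F$. The segment
$F_{[0,m]}$ is induced from a complex $F'$ over some $\cA_s$ with $s<t$. The
module $M=\coker(F_1\to F_0)$ is isomorphic to the image of $F_0$ in $F_{-1}$,
so its underlying object is split. It has the resolution
$$G=(F_m/\partial F_{m+1}\to F_{m-1}\to\dots\to F_0).$$

The comparison theorem gives a chain map $F'\to\cL_s\otimes M$ over $M$. This
induces $\alpha:F_{[0,m]}\to\cL_t\otimes M$ with
$\alpha(\bar F)\subseteq J_{r_s}^{\otimes m}\otimes M$. The terms of
$\cL_t\otimes M$ in degrees below $m$ are projective, so there is also a chain
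map $\phi:\cL_t\otimes M\to G$ over $M$. Take $Y,\Sigma,\tau$ from Proposition
\ref{s2.4}. The composite
$$(1\otimes\phi)(\tau\otimes1)\alpha:\;F_{[0,m]}\to\cY\otimes G$$
lifts the unit $M\to\cY\otimes M$, and so is homotopic to the canonical map. It
sends $\bar F$ into $\Sigma\otimes\cA_t\otimes G_m$.

Lift its top component to $\beta:F_m\to\cY\otimes F_m$ with
$\beta(\bar F)\subseteq\Sigma\otimes\cA_t\otimes F_m$, and lift the last
component of the homotopy to $\chi':F_{m-1}\to\cY\otimes F_m$. By projectivity,
$\beta-1-\chi'\partial=\partial\chi$ for some $\chi$.

For almost all $i$, these maps give $(Y\otimes A)$-maps between the modules
$F^{(i)}$ which satisfy the same identity. The hypotheses of Lemma \ref{s4.1}
hold with $r=r_s$ and $l=r_t$, by (\ref{thin}).
\end{proof}

\subsection{Proof of Theorem \ref{s0.2}}\label{s4.3}
Take $\cP$ and $d\leq\gamma\leq D$ from Proposition \ref{s3.5}. The compact
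right module $H^d(\cP^\vee)$ has a resolution $\cP'$ by finite free modules, and
there is a quasi-isomorphism $\cP'\to\cP^\vee[d]$. Its dual has components
$\cP_j\to(\cP'_{d-j})^\vee$. For almost all $i$ these give a chain map
$$\cP^{(i)}_{[0,d+1]}\longrightarrow G,$$
where $G_j$ is the $A$-dual of $(\cP'_{d-j})^{(i)}$ for $0\leq j\leq d$, and is
zero otherwise. Apply Proposition \ref{s4.2}, for right modules, to the cone of
the quasi-isomorphism. It shows that for almost all $i$ the cone of the
displayed map has $H_1=0$. So that map is injective on $H_0$.

Let $P$ be a resolution of $k$ by finitely generated free $A$-modules. The same
matrices define a complex of finite free $\cA_t$-modules, which maps to $\cP$
over $k$. For almost all $i$ we obtain a chain map
$P_{[0,d+1]}\to\cP^{(i)}_{[0,d+1]}$ which respects the augmentations, and so is
injective on $H_0$. Fix one suitable $i$. The composite extends by zero to a
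chain map $P\to G$ for which $k\to H_0(G)$ is injective.

Let $I$ be an injective $A$-module. The embedding $I\to H_0(G)\otimes I$
splits. In the derived category it factors through $G\otimes I$, a complex of
free modules in degrees $0,\dots,d$. Thus $I$ has flat dimension at most $d$.
For a finitely generated right module $M$ and $j>d$ we conclude that
$$\Ext^j_{A^{\sf op}}(M,A)^*\cong\Tor_j^A(M,A^*)=0.$$
Hence $\injdim A_A\leq d$. The antipode shows that
$\injdim{}_AA=\injdim A_A$. \qed

\section{The AS-Gorenstein condition}

In this section $A$ has regular growth. Then $R_i=1$, $\lambda_i=i^2$ is a
window of exponent $D$, with $r_{1/2}=i$, and we work in this window. Fix a
resolution $P$ of $k$ by finitely generated free $A$-modules
$P_q=A\otimes\bar P_q$, with $P_0=A$. Let $P\langle t\rangle$ be the complex of
finite free $\cA_t$-modules defined by the same matrices.

\subsection{The homology of $P\langle t\rangle$}\label{s5.1}

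\begin{proposition}
For every choice of ultrafilter, and all $q$ and $t$, we have
$H_q(P\langle t\rangle)\preceq1$.
\end{proposition}

\begin{proof}
We have $H_0(P\langle t\rangle)=k$. Let $q>0$, and assume the result in lower
degrees. Let $Z(n)$ be the space of cycles in $A_n\bar P_q$, and put
$B(n)=\partial(A_n\bar P_{q+1})$. Fix $\eta>0$ with $\theta=(D+1)\eta<1$, and
write $n^+=\lfloor n^{1+\eta}\rfloor$.

Take $s=1/2$ and $t=(1+\eta)/2$. Consider the spectral sequence
$$\Tor_p^{\cA_s}(\cA_t,H_j(P\langle s\rangle))\;\Longrightarrow\;
H_{p+j}(P\langle t\rangle).$$
By induction and Proposition \ref{s2.5}, the cokernel of the edge map
$\cA_t\otimes_{\cA_s}H_q(P\langle s\rangle)\to H_q(P\langle t\rangle)$ is
$\preceq i^{D\eta}$. Apply this to the compact object $Z(4i)$. We find that
\begin{equation}\label{new}
Z(4n)\ \text{ has dimension at most $n^\theta$ modulo }\ A_{n^+}Z(n)+B(n^+)
\end{equation}
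for almost all $n$. The ultrafilter being arbitrary, (\ref{new}) holds for all
large $n$.

Choose a large $n_0$ and put $n_j=2^jn_0$. As $P$ is exact in degree $q$, there
is $b_0$ with $Z(2n_0)\subseteq B(b_0)$. Put $b_{j+1}=b_j+n_j^+$, and let $e_j$
be the dimension of $Z(2n_j)$ modulo $B(b_j)$. We claim that
$$e_j\leq n_0^\theta+\dots+n_{j-1}^\theta.$$
This holds for $j=0$. If it holds for $j$, then
$e_j\leq n_j^\theta/(2^\theta-1)<n_j$, since $n_0$ is large. So there is
$a\in[n_j,2n_j)$ with $Z(a+1)\subseteq Z(a)+B(b_j)$. Since
$A_1Z(a)\subseteq Z(a+1)$, induction on $l$ gives
$A_lZ(a)\subseteq Z(a)+B(b_j+l)$. Therefore
$$A_{n_j^+}Z(n_j)+B(n_j^+)\subseteq Z(2n_j)+B(b_{j+1}).$$
Now (\ref{new}) gives $e_{j+1}\leq e_j+n_j^\theta$, proving the claim.

It follows that, for some integer $c$ and all $n\geq1$, the space $Z(n)$ has
dimension at most $cn^\theta$ modulo $B(cn^+)$. As $\eta$ can be arbitrarily
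small, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{s0.3} and Corollary \ref{s0.4}}\label{s5.2}
Fix $j$ and put $E=\Ext^j_A(k,A)$, a finitely generated right module. Let $E(n)$
consist of the classes of cocycles which send $\bar P_j$ into $A_n$. Choose a
space $Z_n$ of such cocycles mapping bijectively onto $E(n)$. Since
$H_j(A^*\otimes_AP)=E^*$, there is a space $W_n$ of cycles in
$A^*\otimes_AP_j$ which evaluation maps bijectively onto $Z_n^*$.

Put $s=1/2$, and form the module $M=M_{3i}$ of (\ref{dualball}) over $\cA_s$. The
isomorphism $(W_i)\to(Z_i^*)$ factors through
$H_j(M\otimes_{\cA_s}P\langle s\rangle)$. This object has a finite filtration by
subquotients of the objects $\Tor_p^{\cA_s}(M,H_{j-p}(P\langle s\rangle))$. As
$h(3i)/h(i)=i^{o(1)}$, these are $\preceq1$ by Propositions \ref{s2.5} and
\ref{s5.1}. Hence $\dim E(i)\leq\sqrt i$ for almost all $i$.

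Let $U=E(c)$ generate $E$. Then $UA_n\subseteq E(c+n)$, so the chain of
subspaces $UA_n$ cannot increase strictly at every step. Once $UA_n=UA_{n+1}$,
we have $E=UA_n$. Thus every $\Ext^j_A(k,A)$ is finite dimensional.

By Theorem \ref{s0.2} and the double Ext spectral sequence
\cite[(3.2.2)]{BZ}, these groups are not all zero. Let $d$ be the lowest degree
of a non-zero one, and apply Lemma \ref{s3.4} with $H=A$ and
$T=\Ext_A^d(k,A)$. We find that $\Ext^j_A(k,A)$ is one-dimensional for $j=d$
and zero otherwise, and that injective modules have flat dimension at most $d$.
As in (\ref{s4.3}), $A$ then has injective dimension $d$. The antipode gives the
right-hand statements. So $A$ is AS-Gorenstein, and $d\leq D$ by Theorem
\ref{s0.2}.

By \cite[Proposition 4.5]{BZ}, a noetherian AS-Gorenstein Hopf algebra of
dimension $d$ with bijective antipode has rigid dualising complex
${}^{S^2\xi}A^1[d]$. If its global dimension is finite, the isomorphisms in
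Corollary \ref{s0.4} are \cite[Corollary 5.2, Theorems 3.4 and 5.3]{BZ}. \qed

\section{Examples}

\subsection{Filtered Hopf algebras}
In contrast with \cite{LWZ}, the following criterion asks for no normal
elements in the associated graded algebra.

\begin{proposition}
Let $A$ be a Hopf algebra with an exhaustive algebra filtration
$F_0\subseteq F_1\subseteq\cdots$ by finite dimensional subspaces. If
$\operatorname{gr}A$ is noetherian and has rational Hilbert series, then $A$
satisfies the conclusions of Theorem \ref{s0.3}.
\end{proposition}

\begin{proof}
A locally finite graded noetherian algebra is affine, and has subexponential
growth \cite{SZ}. So $A$ is affine and noetherian, and the Hilbert series has no
poles in the open unit disc. By the theorems of Fatou and Kronecker its poles
are roots of unity. Hence $\dim F_n$ is eventually a non-decreasing
quasi-polynomial, and lies between two positive multiples of a power of $n$.
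Since $\operatorname{gr}A$ is affine, there is $c$ such that
$F_n\subseteq(F_c)^n\subseteq F_{cn}$ for all $n\geq1$. Thus $A$ has regular
growth.
\end{proof}

The Hilbert series is rational whenever $\operatorname{gr}A$ is connected,
noetherian and of finite global dimension. The proposition also applies to the
bosonisation $B\#H$, where $H$ is a finite dimensional Hopf algebra and $B$ is a
noetherian connected graded Hopf algebra of finite global dimension in the
category of Yetter--Drinfeld modules over $H$. No assumption on the braiding is
needed.

\subsection{The bound}
Equality holds in Theorem \ref{s0.2} for enveloping algebras of finite
dimensional Lie algebras. The inequality can be strict: the group algebra of the
integral Heisenberg group has injective dimension $3$ and GK-dimension $4$.

Regular growth was used only in \S5. A positive answer to the following question
would therefore extend Theorem \ref{s0.3} to all the algebras of Theorem
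\ref{s0.2}.

\begin{question}
Does every affine noetherian Hopf algebra of finite GK-dimension have regular
growth?
\end{question}

\end{document}
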